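\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{Example}[thm]{Example}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\FAut}{FAut}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ve}{\varepsilon}
\newcommand{\zz}{\mathbb Z}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ce}{\mathcal E}

\begin{document}

\title{Mealy automata with almost optimal diameter and mixing time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To first order, random regular graphs have the smallest possible diameter and mixing time. We show that finite automata come arbitrarily close. For every $d\ge3$ and $\ve>0$ we construct a binary \emph{Mealy automaton} whose $d$-regular Schreier graphs form a tower of $2$-lifts, are two-sided expanders, and have diameter and mixing time within a factor $1+\ve$ of optimal. The diameter is about half of what the Ramanujan property guarantees. In contrast, we show that almost all automata do not give expanders.
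\end{abstract}

\maketitle

\section{Introduction}

A Mealy automaton acting on binary words defines a tower of $2$-lifts in which the neighbors of a vertex are computed in one pass and in constant memory. In~\cite{MP}, Malyshev and Pak proposed such towers as a derandomization of the random $2$-lifts of Bilu and Linial~\cite{BL}. They proved that the Aleshin and Bellaterra graphs on $2^n$ vertices have diameter $O(n^2)$, and conjectured that both families are expanders. Kharlampovich and Vdovina have recently proved these conjectures~\cite{KV1,KV2}, so the diameters are linear in~$n$. We ask how closely an automaton can match a random graph.

Let $\Gamma$ be a $d$-regular graph with $N$ vertices, $d\ge 3$. Write $\tmix(\Gamma,\alpha)$ for the first time at which the simple random walk, from every starting vertex, is within total variation distance $\alpha$ of uniform. Comparison with the $d$-regular tree gives, for fixed $0<\alpha<1$,
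\begin{equation}\label{eq:lower}
\diam(\Gamma)\ge(1-o(1))\log_{d-1}N,\qquad
\tmix(\Gamma,\alpha)\ge(1-o(1))\,\tfrac{d}{d-2}\log_{d-1}N .
\end{equation}
Random regular graphs attain both bounds~\cite{BV,LS}. Our main result is the following.

\begin{thm}\label{thm:main}
For every $d\ge3$ and $\ve>0$ there is an invertible Mealy automaton on the alphabet $\{0,1\}$, and $d$ of its states acting as involutions, whose Schreier graphs $\Gamma_n$ are two-sided expanders and satisfy
$$
\diam(\Gamma_n)\le(1+\ve)\log_{d-1}2^n,\qquad
\tmix(\Gamma_n,\alpha)\le(1+\ve)\,\tfrac d{d-2}\log_{d-1}2^n
$$
for each fixed $0<\alpha<1$ and all sufficiently large $n$.
\end{thm}

Here \emph{two-sided} means that all eigenvalues on nonconstant functions lie in a fixed closed subinterval of $(-d,d)$. Call a family of graphs \emph{very explicit} if the neighbors of a vertex can be listed in time polynomial in the length of its name. Letting $\ve$ tend to zero slowly, we obtain:

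\begin{cor}\label{cor:explicit}
For every $d\ge3$ there is a very explicit family of $d$-regular graphs, one on $2^n$ vertices for each $n$, which attains both bounds in \eqref{eq:lower}. In particular, the random walk on these graphs has cutoff.
\end{cor}

Ramanujan graphs have optimal mixing time~\cite{LP}. For certain degrees they are generated by automata~\cite{BGV,KV1}; see also~\cite{KPV}. For arbitrary degree, the near-Ramanujan graphs of~\cite{MOP} and the Ramanujan graphs of~\cite{OAI} are constructed in time polynomial in $N$, not in $\log N$. For the diameter, the Ramanujan property gives only $(2+o(1))\log_{d-1}N$, and infinitely many of the graphs of~\cite{LPS} have diameter at least $(\frac43-o(1))\log_{d-1}N$, see~\cite{Sar}. The explicit cubic graphs of Jerrum and Skyum~\cite{JS} and of Capalbo~\cite{Cap} have diameter about $1.47\log_2N$ and $1.413\log_2N$.

Our automaton first reads a vertex of a fixed graph of large girth. Along most edges of that graph it copies the rest of the word. Along a sparse set of edges it applies a long product of Bellaterra generators. These products are chosen so that almost all the entropy of a random walk is passed to the Bellaterra graph, where it is used without waste. Along a much sparser set of edges it applies affine maps, which give short paths between \emph{all} pairs of vertices.

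The method has a cost. The spectral gap is uniform in $n$ but tends to zero with $\ve$, so our graphs are not near-Ramanujan, and the family in Corollary~\ref{cor:explicit} has no uniform gap. See Section~\ref{sec:remarks} for this and for the sources of the ideas.

Malyshev and Pak also asked for conditions under which an automaton gives expanders. We show that some structure is needed. An automaton is \emph{synchronizing} if some word, called a \emph{reset word}, sends all states to the same state.

\begin{thm}\label{thm:sync}
The Schreier graphs of a synchronizing invertible automaton, with respect to its states, are not expanders.
\end{thm}

Over a fixed alphabet with at least two letters, a uniformly random transition function on $k$ states is synchronizing with probability tending to $1$ as $k\to\infty$, see~\cite{Ber}. So Theorem~\ref{thm:sync} applies to almost all invertible automata.

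\section{Mealy automata}

A \emph{Mealy automaton} consists of a finite set of states $Q$, a finite alphabet $A$, a transition function $\tau:Q\times A\to Q$ and an output function $\sigma:Q\times A\to A$. It is \emph{invertible} if each $\sigma(q,\cdot)$ is a permutation. Each state then acts as an automorphism of the tree of words, by the rule
$$
q(yx)=\sigma(q,y)\,q'(x),\qquad q'=\tau(q,y),\quad y\in A,\ x\in A^*.
$$
Except in Section~\ref{sec:sync} we take $A=\{0,1\}$. The automorphisms arising in this way form a group $\FAut$, and any finitely many of them are states of a single automaton. We use two examples.

\begin{Example}
The \emph{Bellaterra automaton} has three states, all involutions:
\begin{align*}
a(0x)&=0\,b(x),& b(0x)&=0\,c(x),& c(0x)&=1\,a(x),\\
a(1x)&=1\,c(x),& b(1x)&=1\,b(x),& c(1x)&=0\,a(x).
\end{align*}
\end{Example}

\begin{thm}[Kharlampovich--Vdovina~\cite{KV1}]\label{thm:KV}
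For every $n$, the operator $a+b+c$ has norm at most $2\sqrt2$ on functions of mean zero on $\{0,1\}^n$.
\end{thm}

Let $S_j$ be the set of words of length $j$ in $a,b,c$ with no two equal consecutive letters. It has $3\cdot2^{j-1}$ elements, and reversing a word inverts its action.

\begin{lemma}\label{lem:sphere}
For all $j\ge1$ and all $n$, averaging over $S_j$ has norm at most $(j+1)2^{-j/2}$ on functions of mean zero on $\{0,1\}^n$.
\end{lemma}
\begin{proof}
The sum of the elements of $S_j$ is $P_j(a+b+c)$, where $P_j$ is the nonbacktracking polynomial given by
$$
P_j(2\sqrt2\cos\phi)=2^{j/2}\,\frac{\sin(j+1)\phi-\frac12\sin(j-1)\phi}{\sin\phi}.
$$
This is at most $\frac32(j+1)2^{j/2}$ in absolute value. Apply Theorem~\ref{thm:KV} and divide by $|S_j|$.
\end{proof}

\begin{Example}\label{ex:affine}
Identify $\{0,1\}^n$ with $\zz/2^n\zz$, least significant digit first. For odd $D\ge3$ and $0\le i<D$, the map $\alpha_i(x)=Dx+i$ is in $\FAut$; the states are the carries. A composition of $m$ such maps has the form $x\mapsto D^mx+z$, and every integer $0\le z<D^m$ occurs. So any $x$ can be sent to any $y$ by a composition of $\lceil n/\log_2D\rceil$ of the maps~$\alpha_i$.
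\end{Example}

\section{Schreier graphs}\label{sec:schreier}

Given tree automorphisms $s_1,\dots,s_d$ which are involutions, the \emph{Schreier graph} on level $n$ has vertex set $\{0,1\}^n$ and adjacency operator $s_1+\dots+s_d$. Erasing the last letter is a two-sheeted covering, so these graphs form a tower of $2$-lifts. The \emph{girth} is the least length of a nonempty reduced word in the $s_i$ which has a fixed point.

Let $H=(V,E)$ be such a graph on a level $V=\{0,1\}^\nu$, with girth at least $3$. Assign a \emph{voltage} $g_e\in\FAut$ to each directed edge $e$, so that opposite edges have inverse voltages. Define
$$
\tilde s_i(vx)=s_i(v)\,g_e(x),\qquad v\in V,
$$
where $e$ is the edge from $v$ to $s_i(v)$. On shorter words let $\tilde s_i$ act as $s_i$. The $\tilde s_i$ are involutions in $\FAut$, since only finitely many voltages are used. Their Schreier graph $\Gamma_{\nu+n}$ covers $H$ with fiber $\{0,1\}^n$. It remains to choose $H$ and the voltages.

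\section{The base graph}

From now on $d\ge3$ is fixed.

\begin{lemma}\label{lem:base}
There are constants $0<\gamma\le1$ and $c_0>0$, and arbitrarily large $d$-regular Schreier graphs $H$ as above, with girth at least $c_0\log|V|$ and with all eigenvalues on nonconstant functions in $[-d+\gamma,\,d-\gamma]$.
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_d\in\mathrm{PGL}_2(\zz)$ be the reflections in the sides of the ideal hyperbolic polygon with vertices $\infty,0,1,\dots,d-2$, where $s_1=\mathrm{diag}(-1,1)$. They generate a free product $W$ of $d$ groups of order two, which has finite index in $\mathrm{PGL}_2(\zz)$. Each $s_i$ is conjugate to $s_1$, so it is congruent to $I$ modulo $2$. Hence the image $G_m$ of $W$ in $\mathrm{GL}_2(\zz/2^m\zz)/\{\pm I\}$ is a $2$-group.

By Selberg's theorem, $\mathrm{PSL}_2(\zz)$ has property $(\tau)$ with respect to its principal congruence subgroups~\cite{Lub}. Property $(\tau)$ passes in both directions between a group and a normal subgroup of finite index, when the family of normal subgroups is intersected with the latter (see~\cite{AE} and~\cite[\S2.3]{SG}). So the Cayley graphs of the $G_m$ have second eigenvalue at most $d-\gamma$ for some $0<\gamma\le 1$. For $m\ge2$ they are bipartite, and the eigenfunction for $-d$ is the determinant. All eigenvalues other than $\pm d$ therefore lie in $[-d+\gamma,d-\gamma]$.

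We remove the eigenvalue $-d$ by taking a quotient. Put $J=\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$, so $J^2=0$. Since $W$ has finite index, it contains $g=s_1(I+zJ)$ for nonzero integers $z$ divisible by arbitrarily high powers of $2$. We have $\det g=-1$ and $\tr g=-2z$. Let $2^v$ be the largest power of $2$ dividing $2z$, and put $m=v+1$. Then
$$
g^2=(\tr g)\,g+I\equiv(1+2^v)I\pmod{2^m}.
$$
So each element of $\langle g\rangle\le G_m$ is either congruent to $\pm I$ modulo $2^v$, or has trace congruent to $2^v$ modulo $2^{v+1}$. Both conditions are invariant under conjugation. A matrix other than $\pm I$ with entries less than $2^{v-2}$ in absolute value satisfies neither. The entries of a word in the $s_i$ grow at most exponentially in its length, so the Schreier graph $H$ of $G_m/\langle g\rangle$ has girth $\Omega(v)$. It has at most $2^{4m}$ vertices.

The determinant does not descend to $H$, which gives the eigenvalue bound. Finally, $\langle g\rangle$ is joined to the $2$-group $G_m$ by a chain of subgroups, each of index two in the next. This identifies $V$ with a level of the binary tree, on which $G_m$ acts by tree automorphisms.
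\end{proof}

The distance between two edges is the least distance between their endpoints. Fix a maximal set of edges at pairwise distance greater than $2r$. Call these edges \emph{special}, and the others \emph{ordinary}. Let $E^\circ$ be the set of ordinary edges.

\begin{lemma}\label{lem:ordinary}
Suppose $8(d-1)^{-r}\le\gamma$, and $H$ has girth greater than $2r+1$.

\textup{(a)} For every function $f$ from $V$ to a Hilbert space, with mean $\bar f$,
$$
\sum_{uv\in E^\circ}\|f(u)-f(v)\|^2\ge\frac\gamma{10}\sum_v\|f(v)-\bar f\|^2,\qquad
\sum_{uv\in E^\circ}\|f(u)+f(v)\|^2\ge\frac\gamma{10}\sum_v\|f(v)\|^2 .
$$
In particular, the ordinary edges form a connected spanning subgraph.

\textup{(b)} Suppose $2R$ is less than the girth. From any vertex, ordinary paths of length at most $R+2r+1$ reach endpoints of at least
$$
K=\frac{2^{-\lceil R/r\rceil}(d-1)^R}{2d^{2r+2}}
$$
distinct special edges.
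\end{lemma}
\begin{proof}
(a) For the first inequality, assume $\bar f=0$. Write $\ce^\circ$ for its left side and $\|f\|^2=\sum_v\|f(v)\|^2$. For each endpoint $u$ of a special edge, let $T_u$ be the $(d-1)$-ary tree of depth $r$ growing from $u$ away from that edge. These trees are disjoint and contain only ordinary edges.

Average over the paths from $u$ to the leaves of $T_u$. This writes $f(u)$ as the mean of $f$ on the leaves plus a weighted sum of differences along edges, where an edge at depth $i$ has weight $(d-1)^{-i}$. The squares of the weights sum to at most $1$. By the Cauchy--Schwarz inequality,
$$
\|f(u)\|^2\le2(d-1)^{-r}\sum_{v\in T_u}\|f(v)\|^2+2\sum_{vv'\in T_u}\|f(v)-f(v')\|^2 .
$$
So the special edges contribute at most $4(d-1)^{-r}\|f\|^2+4\ce^\circ$ to $\sum_{uv\in E}\|f(u)-f(v)\|^2$. This sum is at least $\gamma\|f\|^2$. Hence $5\ce^\circ\ge\frac\gamma2\|f\|^2$.

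The second inequality is proved in the same way, with alternating signs along the paths, starting from $\sum_{uv\in E}\|f(u)+f(v)\|^2\ge\gamma\|f\|^2$.

(b) Continue a nonbacktracking path by at most $r$ steps. At most one of the available edges is special, and it lies on at most half of the continuations. So at least $2^{-\lceil R/r\rceil}(d-1)^R$ ordinary nonbacktracking paths of length $R$ start at each vertex. Their endpoints are distinct.

By maximality, every vertex is within distance $2r+1$ of a special edge, and a shortest path to a nearest one is ordinary. Each special edge is this close to at most $2d^{2r+2}$ vertices.
\end{proof}

\section{The automaton}\label{sec:automaton}

We may assume $\ve\le1$. Put $h=\log_2(d-1)$. Given $r$, let $1/p$ be the number of edges of the $d$-regular tree within distance $2r$ of a given edge, including itself. Put
$$
j=\lfloor h/p\rfloor-1,\qquad S=S_j,\qquad\theta=(j+1)2^{-j/2}.
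$$
Then
\begin{equation}\label{eq:rate}
p\log_2|S|\le h .
\end{equation}
As $r\to\infty$ we have $p\to0$ and $p\log_2(\theta^{-2})\to h$. Fix $r$ so large that
\begin{equation}\label{eq:r}
8(d-1)^{-r}\le\gamma,\qquad\theta\le\frac12,\qquad\frac h{h-1/r}<1+\ve,\qquad p\log_2(\theta^{-2})\ge\frac h{1+\ve/8}.
\end{equation}
Next put
$$
\eta=\frac{p\gamma}{100d},\qquad\delta=\frac{\ve\eta}{100}.
$$
A block length $k$ is chosen in Lemma~\ref{lem:entropy}, in terms of these constants. The graph $H$ from Lemma~\ref{lem:base} is chosen last, and is sufficiently large.

Let $R$ be the integer part of one third of the girth of $H$. Take $K$ from Lemma~\ref{lem:ordinary}(b), let $D$ be the largest odd integer at most $K/R^5$, and put $\beta=R^{-2}$. As $H$ grows,
\begin{equation}\label{eq:D}
\log_2D=(h-1/r+o(1))R,\qquad\log|V|=O(R).
\end{equation}

We choose the voltages at random, in three steps.

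\begin{enumerate}
\item Give the edges independent uniform weights in $[0,1]$. \emph{Mark} an edge if its weight exceeds that of every other edge within distance $2r$. Each edge is marked with probability $p$. Marked edges are at pairwise distance greater than $2r$. Extend them to a maximal set with this property, and take that as the set of special edges.
\item Give each marked edge, in one direction, an independent uniform \emph{label} from $S$. In the other direction its label is the reversed word.
\item Make each special edge a \emph{port} with probability $\beta$, independently. Give each port a uniform orientation and a uniform \emph{digit} $0\le i<D$.
\end{enumerate}

A port with digit $i$ has voltage $\alpha_i$ in its chosen orientation. A marked edge which is not a port has its label as voltage. All other edges have trivial voltage. Note that a marked port has a label, although the label does not act.

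We now measure how close the labels along a path are to independent uniform elements of $S$. Let $\pi$ be a nonbacktracking path of length $k$ which continues a directed edge $e$. Let $w(\pi)$ be the list of labels of its marked edges, in order. For a list $w$ with $|w|$ entries, let $P_e(w)$ be the fraction of the $(d-1)^k$ continuations $\pi$ of $e$ with $w(\pi)=w$. Put
$$
\Delta(e,w)=\log_2\bigl(1+P_e(w)\,|S|^{|w|}\bigr).
$$

\begin{lemma}\label{lem:entropy}
There is a $k$ with $\log_2(k+1)\le\delta k$ such that, for all sufficiently large $H$ and all $e$ and $\pi$, the expectation of $\Delta(e,w(\pi))$ is at most $\delta k/4$.
\end{lemma}
\begin{proof}
Assume the girth is much larger than $k+r$. Condition on the marks, and let $m_i$ be the number of marked edges among the first $i$ edges of $\pi$.

At most a fraction $(d-1)^{-i}$ of the continuations $\pi'$ of $e$ share exactly their first $i$ edges with $\pi$. The remaining edges of $\pi$ and $\pi'$ are all distinct. So $w(\pi')=w(\pi)$ has probability either $0$ or $|S|^{-(m_k-m_i)}$. Therefore
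$$
\mathbb E\bigl[P_e(w(\pi))\,|S|^{m_k}\bigr]\le\sum_{i=0}^k2^{-hi}|S|^{m_i}.
$$
By Jensen's inequality and \eqref{eq:rate}, the conditional expectation of $\Delta(e,w(\pi))$ is at most
$$
\log_2(k+2)+\log_2|S|\cdot\max_{i\le k}|m_i-pi| .
$$
The marks along $\pi$ have the same law as along a geodesic in the tree. There they form a stationary, finitely dependent sequence of density $p$. By the strong law of large numbers and bounded convergence, the last maximum has expectation $o(k)$. Take $k$ large.
\end{proof}

\begin{lemma}\label{lem:choice}
For sufficiently large $H$, some outcome has all of the following properties.
\begin{itemize}
\item[(i)] The average of $\Delta(e,w(\pi))$ over all pairs $(e,\pi)$ is at most $\delta k$.
\item[(ii)] At most a fraction $10\beta$ of the edges are ports.
\item[(iii)] At least a fraction $(1-\delta)p$ of the edges are marked. For each $s\in S$, at least a fraction $p/(2|S|)$ of the directed edges have label $s$ and are not ports.
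\item[(iv)] For every vertex $v$ and digit $i$, an ordinary path of length at most $R+2r+1$ leads from $v$ to the tail of a port with digit $i$.
\end{itemize}
\end{lemma}
\begin{proof}
By Markov's inequality, (i) fails with probability at most $1/4$, and (ii) with probability at most $1/10$. The counts in (iii) are sums of indicators with bounded range of dependence, so (iii) fails with probability $o(1)$ by Chebyshev's inequality.

For (iv), condition on the special edges. Each of the at least $K$ edges given by Lemma~\ref{lem:ordinary}(b) is a port with the required orientation and digit with probability $\beta/(2D)$, independently. So (iv) fails with probability at most
$$
|V|\,D\,e^{-\beta K/(2D)}\le|V|\,D\,e^{-R^3/2},
$$
which is $o(1)$ by \eqref{eq:D}.
\end{proof}

Fix such an outcome. Section~\ref{sec:schreier} now gives an automaton and its Schreier graphs. We show that they satisfy Theorem~\ref{thm:main}. Since $\log_{d-1}2^{\nu+n}\ge n/h$, it suffices to bound the diameter and mixing time of $\Gamma_{\nu+n}$ in terms of $n/h$.

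\section{Expansion and diameter}

For the next section it is essential that the following bound does not depend on $k$ or $H$.

\begin{lemma}\label{lem:gap}
On every level, the transition operator of the simple random walk has norm at most $1-\eta$ on functions of mean zero.
\end{lemma}
\begin{proof}
Lower levels are quotients of higher ones, so consider $\Gamma_{\nu+n}$, with adjacency operator $M$. View a function on it as a map $f:V\to\ell^2(\{0,1\}^n)$. Orient each edge $e=uv$ of $H$ arbitrarily. Then
$$
\langle f,(d\pm M)f\rangle=\sum_{e=uv}\|f(u)\pm f(v)\circ g_e\|^2 .
$$
Ordinary edges have trivial voltage, so Lemma~\ref{lem:ordinary}(a) gives $d+M\ge\gamma/10$.

Now suppose $f$ has mean zero on $\Gamma_{\nu+n}$, and put $\ce=\langle f,(d-M)f\rangle$. The function $\bar f=|V|^{-1}\sum_vf(v)$ has mean zero on the fiber. Put $f'(v)=f(v)-\bar f$. By Lemma~\ref{lem:ordinary}(a), $\|f'\|^2\le10\,\ce/\gamma$.

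For a marked edge $e=uv$ which is not a port,
$$
\|\bar f-\bar f\circ g_e\|^2\le3\bigl(\|f(u)-f(v)\circ g_e\|^2+\|f'(u)\|^2+\|f'(v)\|^2\bigr).
$$
These edges form a matching, so the right sides sum to at most $3\ce+3\|f'\|^2\le33\,\ce/\gamma$. By (iii) and Lemma~\ref{lem:sphere}, the left sides sum to at least
$$
\tfrac12\,p|E|\cdot2(1-\theta)\|\bar f\|^2\ge\tfrac12\,p|V|\,\|\bar f\|^2 .
$$
Hence $\|f\|^2=|V|\|\bar f\|^2+\|f'\|^2\le76\,\ce/(p\gamma)$. Divide both bounds by $d$.
\end{proof}

\begin{lemma}\label{lem:diam}
If $H$ is sufficiently large, then $\diam(\Gamma_{\nu+n})\le(1+\ve)n/h$ for all large $n$.
\end{lemma}
\begin{proof}
Let $vx$ and $v'y$ be vertices, with $v,v'\in V$. By Example~\ref{ex:affine}, some sequence of $\lceil n/\log_2D\rceil$ maps $\alpha_i$ sends $x$ to $y$. Apply them in order, each time using (iv) to walk to a suitable port and then crossing it. Ordinary edges do not change the fiber coordinate, so we arrive at $v''y$ for some $v''\in V$. Finish with an ordinary path from $v''$ to $v'$. This shows that
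$$
\diam(\Gamma_{\nu+n})\le\lceil n/\log_2D\rceil\,(R+2r+2)+|V| .
$$
By \eqref{eq:D}, the ratio $(R+2r+2)/\log_2D$ tends to $1/(h-1/r)$ as $H$ grows. By \eqref{eq:r}, this limit is less than $(1+\ve)/h$.
\end{proof}

\section{Mixing}\label{sec:mixing}

In this section $H$ is fixed and $n\to\infty$. Constants denoted by $C$ may depend on the automaton. Norms $\|\cdot\|_2$ refer to counting measure. Put $\ell_0=\lceil(1+\ve/4)n/h\rceil$.

\begin{lemma}\label{lem:flat}
Let $\ell_0\le\ell\le2\ell_0$. The law of the endpoint of a nonbacktracking random walk of length $\ell$ in $\Gamma_{\nu+n}$ is a sum $\mu+\mu'$ of nonnegative measures, where $\mu'$ has mass $o(1)$ and
$$
\|\mu\|_2\le C\,2^{4\delta\ell-n/2}.
$$
The estimates are uniform in $\ell$ and in the starting vertex.
\end{lemma}
\begin{proof}
The walk projects to a nonbacktracking random walk on $H$. Since $H$ is connected, non-bipartite and of degree at least $3$, this is an irreducible aperiodic Markov chain on directed edges, with uniform stationary law (see, e.g., \cite{LP}).

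Cut the projected path into its first edge $e_0$, then $B=\lfloor(\ell-1)/k\rfloor$ blocks of length $k$, and a remainder. Let $w_i$ be the list of labels in the $i$-th block, and let $e_i$ be the last edge of that block. Put $m=\sum_i|w_i|$. Call the path \emph{typical} if
$$
\sum_{i=1}^B\Delta(e_{i-1},w_i)\le2\delta\ell,\qquad m\ge(1-2\delta)p\ell,
$$
and it crosses ports at most $11\beta\ell$ times. By (i), (ii), (iii) and the law of large numbers for finite Markov chains, the path is typical with probability $1-o(1)$. Let $\mu$ be the part of the endpoint law which comes from typical paths.

\emph{Step 1: the labels are almost uniform.} Fix lists $w_1,\dots,w_B$ of total length $m$. Given $e_0$, the probability of seeing these lists together with given edges $e_1,\dots,e_B$ is
$$
\prod_{i=1}^BP_{e_{i-1}}(w_i)\ \cdot\ \prod_{i=1}^B\mathbb P(e_i\mid e_{i-1},w_i).
$$
For a typical path, the first product is at most $2^{2\delta\ell}|S|^{-m}$. The second product sums to at most $1$ over $e_B,\dots,e_1$. Therefore
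\begin{equation}\label{eq:words}
\mathbb P(\text{the path is typical and has lists }w_1,\dots,w_B)\le2^{2\delta\ell}|S|^{-m}.
\end{equation}

\emph{Step 2: there are few types.} The \emph{type} of a path records:
\begin{itemize}
\item its first edge and its remainder;
\item the lengths $|w_1|,\dots,|w_B|$;
\item the sequence of port crossings within the blocks. For each crossing we record the digit, the direction, whether the port is marked, and the number of earlier marked edges in the blocks.
\end{itemize}
The number of types of typical paths is at most
$$
C\,(k+1)^{\ell/k}\sum_{s\le11\beta\ell}\binom{\ell+s}{s}(4D)^s .
$$
Since $\beta=R^{-2}$ and $\log D=O(R)$, the sum is $2^{O(\ell/R)}$ for large $\ell$, with an implied constant independent of $H$. We take $H$ large enough that it is at most $2^{\delta\ell}$, and that $11\beta\le\delta p$. By the choice of $k$, there are then at most $C2^{2\delta\ell}$ types.

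\emph{Step 3: each type is spread out.} The fiber coordinate of the endpoint is determined by the starting vertex, the type, and the concatenation $w\in S^m$ of the lists. Indeed, we apply the entries of $w$ in order, omit those belonging to ports, and insert the other voltages specified by the type. For a type $T$, let $\mu_T$ be the law of the result when $w$ is uniform in $S^m$.

The measure $\mu_T$ is obtained from a point mass by applying permutations and at least
$$
m-11\beta\ell\ge(1-3\delta)p\ell
$$
averagings over $S$. By Lemma~\ref{lem:sphere}, its $\ell^2$ distance from the uniform law on $\{0,1\}^n$ is at most $\theta^{(1-3\delta)p\ell}$. By \eqref{eq:r} and $\delta\le\ve/100$,
$$
(1-3\delta)\,p\ell\,\log_2(\theta^{-2})\ \ge\ \frac{(1-3\delta)(1+\ve/4)}{1+\ve/8}\,n\ \ge\ n .
$$
Thus $\|\mu_T\|_2\le2\cdot2^{-n/2}$.

By \eqref{eq:words}, the projection of $\mu$ to the fiber is pointwise at most $2^{2\delta\ell}\sum_T\mu_T$. Projecting a nonnegative measure does not decrease its $\ell^2$ norm. The lemma now follows from Steps 2 and 3.
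\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:gap} and~\ref{lem:diam}, only the mixing time remains. Run the simple random walk for
$$
t_1=\Bigl\lceil(1+\ve/2)\,\frac d{d-2}\cdot\frac nh\Bigr\rceil
$$
steps. Its lift to the $d$-regular tree ends at a distance $\ell$ from the start, and $\ell=(1+\ve/2+o(1))n/h$ with probability $1-o(1)$. Given $\ell$, the endpoint has the law of a nonbacktracking walk of length $\ell$.

For large $n$ we have $2\ell_0\le4n/h$. By Lemma~\ref{lem:flat}, the law at time $t_1$ is therefore $\mu+\mu'$, where $\mu'$ has mass $o(1)$ and $\|\mu\|_2\le C2^{16\delta n/h-n/2}$.

Run the walk for $t_2=\lfloor\ve n/(3h)\rfloor$ more steps. By Lemma~\ref{lem:gap} and the Cauchy--Schwarz inequality, the $\ell^1$ distance from the image of $\mu$ to the constant measure of the same mass is at most
$$
2^{(\nu+n)/2}(1-\eta)^{t_2}\|\mu\|_2\ \le\ C\,2^{(16\delta-\ve\eta/3)\,n/h}=o(1).
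$$
So the walk is within $o(1)$ of uniform at time $t_1+t_2$. For large $n$ this time is at most $(1+\ve)\frac d{d-2}\cdot\frac nh$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
The constants $\gamma$ and $c_0$ depend only on $d$, and we build rational values for them into the algorithm. Given $\ve$, the remaining parameters are computable. The graph $H$ and the voltages can be found by exhaustive search, since the conditions imposed on them are finite checks.

The $o(1)$ terms in this section come from explicit exponential bounds and from laws of large numbers for explicit Markov chains. So Chebyshev's inequality gives a computable level $n_0(\ve)$ beyond which both bounds of Theorem~\ref{thm:main} hold with $\alpha=\ve$.

On input $n$, spend $n$ steps on these computations for $\ve=\frac12,\frac13,\dots$ in turn. Use the last automaton for which they have finished with $n_0(\ve)\le n$, or an arbitrary fixed one if there is none. This takes time polynomial in $n$, and the value of $\ve$ used tends to zero.
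\end{proof}

\section{Synchronizing automata}\label{sec:sync}

\begin{proof}[Proof of Theorem~\ref{thm:sync}]
Let $A$ be the alphabet, with $|A|\ge2$. Fix a state $T$ and a large integer $L$. For a word $x\in A^n$, let $[x]$ be $x$ with its first $K$ letters erased. We claim that for a suitable $K$, independent of $n$, every state $q$ satisfies
\begin{equation}\label{eq:tails}
[T^iq(x)]=[T^{i+1}(x)]\qquad\text{for all }0\le i<L,
\end{equation}
for all but a fraction $L^{-2}$ of the words $x$.

Indeed, $q(x)$ and $T(x)$ agree after the first occurrence of a reset word in $x$. If $y$ and $y'$ agree after some position, then $T(y)$ and $T(y')$ agree after the next occurrence of a reset word in $y$. For uniform $x$, each word $T^i(x)$ is uniform, so it contains a reset word in any given long interval with probability close to $1$. The claim follows by induction on $i$.

Choose $\xi:A^{n-K}\to\{\pm1\}$ uniformly at random, and put
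$$
F(x)=\sum_{i=0}^{L-1}\xi\bigl([T^i(x)]\bigr).
$$
Use the $L^2$ norm of the uniform probability measure on $A^n$. We have $|F\circ T-F|\le2$ everywhere. By \eqref{eq:tails}, $\|F\circ q-F\circ T\|\le2$. Hence $\|F\circ q-F\|\le4$ for every state $q$.

On the other hand, averaging over $\xi$, the expected value of $\|F\|^2$ is at least $L$, and the expected square of the mean of $F$ is $L^2|A|^{K-n}$. So for large $n$, some $\xi$ gives $F$ variance at least $L/2$. The normalized spectral gap is then $O(1/L)$, and $L$ was arbitrary.
\end{proof}

\section{Remarks and further work}\label{sec:remarks}

\subsection{} The graphs in Theorem~\ref{thm:main} use $d$ of the states of the automaton, whereas the Bellaterra graphs use all three. The number of states is enormous. We obtain the automaton by the probabilistic method, that is, by a finite search which does not depend on $n$.

\subsection{} Lowering the diameter by substituting a fixed graph into a de Bruijn graph is the method of Jerrum and Skyum~\cite{JS}. Lemma~\ref{lem:diam} carries it out with a random fixed graph, inside a tower of lifts. Example~\ref{ex:affine} extends the division automaton of~\cite{MP}, whose linear diameter was noted there.

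Using a small graph to feed entropy into a large one goes back to the zig-zag product~\cite{RVW,CRVW}. Lemma~\ref{lem:entropy} is a version for tree codes of Wyner's soft covering lemma~\cite{Wyn}. The passage from nonbacktracking to simple random walk follows~\cite{LS,LP}.

\subsection{} The sharp constant in Theorem~\ref{thm:KV} is needed only for the mixing time. For the expansion and the diameter, any binary automaton generating two-sided expanders could replace the Bellaterra automaton. The paths in Lemma~\ref{lem:diam} can be found in time polynomial in $n$, since one only has to write a number in base $D$.

\subsection{} For fixed $x$, the set of vertices $vx$ with $v\in V$ is left only through special edges. So the spectral gap of our graphs tends to zero with $\ve$, and the construction does not address the following questions.

\begin{problem}
Can the spectral gap in Theorem~\ref{thm:main} be made independent of $\ve$?
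\end{problem}

\begin{problem}
For every $d\ge3$ and $\ve>0$, is there an automaton whose $d$-regular Schreier graphs have all nontrivial eigenvalues at most $2\sqrt{d-1}+\ve$ in absolute value?
\end{problem}

\end{document}
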